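\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{obs}{Observation}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\Konig}{K\"onig}
\newcommand{\WMS}{{\sc Weighted MinSAT}$(\Gamma)$}
\newcommand{\WDFVS}{{\sc Weighted Directed Feedback Vertex Set}}
\newcommand{\SED}{{\sc Stable Edge Deletion}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\defproblem}[3]{\par\vspace{3mm}\noindent\fbox{\begin{minipage}{.95\textwidth}
#1\\ {\bf Input:} #2\\ {\bf Task:} #3\end{minipage}}\par\vspace{3mm}}

\title{Faster Algorithms for Weighted Deletion Problems:\\ \Konig{} Graphs, Boolean Constraints and Directed Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

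\begin{document}
\maketitle

\begin{abstract}
In a weighted deletion problem we look for a solution of minimum weight among those with at most $k$ elements.
We give a deterministic $2^{O(k\log k)}n^{O(1)}$ time algorithm for \WMS{} for every bijunctive language $\Gamma$ with $2K_2$-free Gaifman graphs. Apart from a few simple cases, these are all the Boolean languages for which the problem is not W[1]-hard. They capture the weighted versions of {\sc Almost-2-SAT}, of {\sc Chain SAT}, and of edge deletion to a \Konig{} or a stable graph when a given maximum matching must be kept.
We also solve \WDFVS{} in time $2^{O(k\log^2k)}n^{O(1)}$.
In the earlier algorithms the exponents were of order at least $k^4\log k$ and $k^8\log k$ respectively.
Finally, we show that edge deletion to a stable graph is W[1]-hard when no matching is prescribed, answering a question of Majumdar, Neogi, Raman and Vaishali.
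\end{abstract}

\section{Introduction}
A graph is \emph{\Konig} if its matching number equals its vertex cover number, and \emph{stable} if its matching number equals its fractional matching number. Majumdar, Neogi, Raman and Vaishali~\cite{MNRV} proved that deleting $k$ edges to obtain a \Konig{} graph is W[1]-hard. They also showed that if a given maximum matching must be kept, the problem becomes equivalent to {\sc Almost-2-SAT}, which is fixed-parameter tractable (FPT)~\cite{RS09}. They asked whether deleting $k$ edges to obtain a stable graph is FPT.

{\sc Almost-2-SAT} and {\sc Directed Feedback Vertex Set}~\cite{CLLOR} are two of the central deletion problems in parameterized complexity. Their classical algorithms push a cut greedily, and this fails as soon as the deleted elements have weights. The weighted versions were shown to be FPT by Kim, Kratsch, Pilipczuk and Wahlstr\"om~\cite{FA1,FA3} using \emph{flow-augmentation}. This technique turns an unknown minimal cut of size $k$ in a digraph into a minimum cut. It also led to a dichotomy for Boolean constraints~\cite{FA3}: except for a few simple cases, \WMS{} is W[1]-hard unless $\Gamma$ is bijunctive with $2K_2$-free Gaifman graphs, and then it is FPT.

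The resulting algorithms are far slower than the unweighted ones. One application of flow-augmentation costs a factor $2^{O(k^4\log k)}$~\cite{FA1}, a bound still used in recent work~\cite{DDFGM}. The better factor $2^{O(k\log k)}$ of~\cite{FA2} is for undirected graphs only. For feedback vertex sets the technique is applied to a cut with $O(k^2)$ arcs, which gives $2^{O(k^8\log k)}$. The best published bound without weights is $2^{O(k\log k)}$ (see~\cite{LSX}).

In this paper we show that weights can be handled at a much smaller price.

\begin{theorem}\label{thm:sat}
Let $\Gamma$ be a finite bijunctive language in which every relation has a $2K_2$-free Gaifman graph. Then \WMS{} can be solved in deterministic time $2^{O(k\log k)}n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:dfvs}
\WDFVS{} can be solved in deterministic time $2^{O(k\log^2k)}n^{O(1)}$.
\end{theorem}

The proofs have three ingredients. The first is a form of flow-augmentation whose exponent depends on the \emph{excess} of the cut over the minimum cut (Theorem~\ref{thm:aug}). The second is an algorithm for minimizing arbitrary unary costs under monotone and anti-monotone constraints (Lemma~\ref{lem:ordered}). The third is a way to reuse the work done for one cut in a nested family of cuts (Section~\ref{sec:dfvs}). The bound in terms of the excess is what makes this reuse possible.

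We begin with the question of~\cite{MNRV}, and show that \SED{} is W[1]-hard (Theorem~\ref{thm:hard}). In contrast, its version with a prescribed matching is a special case of Theorem~\ref{thm:sat}.

\section{Preliminaries}
We write $n$ for the size of the input. Weights are positive integers. By $\mu(G)$ we denote the size of a maximum matching of an undirected graph $G$.

\subsection{Parameterized Complexity}
We use the standard notions of fixed-parameter tractability and W[1]-hardness~\cite{book}. To \emph{guess} something means to branch over all possibilities. Branches in which a step cannot be carried out are discarded, and the lightest feasible solution found in any branch is returned. So it suffices to follow the branch in which all guesses are correct.

We use two elementary facts. First, $(\ln n)^t\le t!\,n$, so $(k\log n)^{O(t)}\le (kt)^{O(t)}n^{O(1)}$. Second, a product of $t$ nonzero integers from $[-n,n]$ has at most $t\log_2 n$ prime factors, which gives the following.

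\begin{obs}\label{obs:hash}
For any $t$ nonzero integers from $[-n,n]$ there is a prime $p\le(t\log n)^{O(1)}$ that divides none of them.
\end{obs}

\subsection{Cuts and Flows}
Digraphs may have parallel arcs. Every arc is \emph{soft} (capacity one) or \emph{hard} (infinite capacity). Given vertices $s$ and $t$, a \emph{cut} is a set of soft arcs that meets every $s$--$t$ path. A \emph{flow} is a set of $s$--$t$ paths that share no soft arc. By $\lambda(G)$ we denote the maximum size of a flow, which equals the minimum size of a cut.

The \emph{residual graph} of a flow is obtained by adding the reverse of every arc on its paths and deleting the soft arcs on its paths. A flow is maximum if and only if its residual graph has no $s$--$t$ path.

Let $Z$ be an inclusion-minimal cut. Its \emph{source side} is the set $X$ of vertices reachable from $s$ in $G-Z$. Then $Z$ is the set of arcs leaving $X$, and the head of every arc of $Z$ reaches $t$ by a path outside $X$. A new hard arc is \emph{safe} for $Z$ if it does not leave $X$. After adding safe arcs, $Z$ is still a minimal cut with source side $X$.

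\subsection{Properties of \Konig{} and Stable Graphs}
A \emph{half-integral cover} of a graph is a map $y$ from its vertices to $\{0,\frac12,1\}$ with $y_u+y_v\ge1$ for every edge $uv$. It is \emph{tight} for a matching $M$ if $y_u+y_v=1$ for all $uv\in M$, and $y_v=0$ for all vertices $v$ missed by $M$. The next observation follows from LP duality and the half-integrality of the vertex cover LP.

\begin{obs}\label{obs:tight}
If a matching has a tight half-integral cover, then it is maximum and the graph is stable. In a stable graph every maximum matching has such a cover. The same holds for \Konig{} graphs and covers with values in $\{0,1\}$.
\end{obs}

\section{W[1]-hardness of Stable Edge Deletion}
\SED{} asks whether a graph can be made stable by deleting at most $K$ edges.

\begin{theorem}\label{thm:hard}
\SED{} is W[1]-hard when parameterized by $K$.
\end{theorem}

We use the theorem of Bock et al.~\cite{BCKPS} that deleting a minimum set of edges that makes a graph stable does not change its matching number. Our gadgets are in the spirit of the densest subgraph reduction of~\cite{CGKPSW}.

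\medskip\noindent\textbf{The Reduction.}
Let $(G=(V,E),k)$ be an instance of {\sc Clique} with $k\ge3$. Put $q=\binom k2$ and $K=q+k$. The graph $G'$ consists of the following parts.
\begin{itemize}
\item For each $v\in V$, a triangle $T_v$ and a vertex $a_v$ adjacent to all of $T_v$.
\item For each $e=uv\in E$, a triangle $T_e$ whose three vertices are adjacent to $a_u$ and $a_v$, and a vertex $p_e$ adjacent to one vertex $w_e$ of $T_e$.
\item $q$ \emph{hubs}, each a clique on $2K+3$ vertices. One vertex of each hub is adjacent to every $p_e$.
\end{itemize}
Let $A$ consist of all $a_v$ and $p_e$. The graph $G'-A$ has $|A|+q$ components, all of odd order. Matching each $a_v$ into $T_v$ and each $p_e$ into $T_e$ extends to a matching that misses only $q$ vertices. Hence in every maximum matching, each component has exactly one vertex that is not matched inside it. We call this vertex its \emph{root}. Exactly $q$ roots are missed and the others are matched to $A$.

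\begin{claim}
If $G$ has a clique $U$ of size $k$, then $G'$ can be made stable by deleting $K$ edges.
\end{claim}
\begin{proof}
Call $T_v$ for $v\in U$, and $T_e$ for $e\subseteq U$, \emph{selected}. Give each selected triangle the values $1,0,0$, with $w_e$ getting $1$, and delete the edge between its two zeros. Give value $1$ to $a_v$ for $v\in U$, and value $\frac12$ to all other vertices. This is a half-integral cover of the remaining graph.

Match each $a_v$ into $T_v$, to a zero if $v\in U$. Match the vertices $p_e$ with $e\subseteq U$ to distinct hubs, and every other $p_e$ to $w_e$. Complete the matching inside the components, using an edge with values $1$ and $0$ in each selected triangle. The cover is tight for this matching.
\end{proof}

\begin{claim}
If $G'$ can be made stable by deleting at most $K$ edges, then $G$ has a clique of size $k$.
\end{claim}
\begin{proof}
Let $F$ be a minimum solution. Then $G'-F$ contains a maximum matching $M$ of $G'$ and has a cover $y$ that is tight for $M$. Let $U=\{v:y_{a_v}=1\}$, and let $e(U)$ be the number of edges of $G[U]$. Call a component of $G'-A$ \emph{deficient} if its root has value $0$. The number $N$ of deficient components is at least $q+|U|$.

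No hub is deficient. Indeed, each of the $K+1$ matching edges in a hub has an end of value at most $\frac12$, and the edges from a root of value $0$ to these ends would all be in $F$.

A deficient triangle has values $0,\frac12,\frac12$ or $0,0,1$. So it contains an edge of $F$. If it is adjacent to some $a_v$ with $v\notin U$, then it meets at least three edges of $F$. Only $|U|+e(U)$ triangles have no such neighbour. Therefore
\[q+k\ \ge\ |F|\ \ge\ N+2\max\{0,N-|U|-e(U)\}\ \ge\ q+|U|+2\max\{0,q-e(U)\}.\]
Thus $|U|\le k$. If $|U|<k$, then $q-e(U)\ge k-1$, and so $2(k-1)\le k$, which is false. Hence $|U|=k$ and $e(U)=q$.
\end{proof}

The two claims prove Theorem~\ref{thm:hard}.

\section{Cuts above the Minimum Cut}
This section develops the tools for our two algorithms.

\subsection{Flow-augmentation}
The following theorem strengthens the flow-augmentation theorem of~\cite{FA1} for minimal cuts. From that paper we borrow the idea of tracking the last vertex of a flow path that is reachable in the residual graph.

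\begin{theorem}\label{thm:aug}
Given $G,s,t$ and $k\ge\lambda(G)$, let $d=k-\lambda(G)$. In time $(k\log n)^{O(d)}n^{O(1)}$ one can compute a family of $(k\log n)^{O(d)}$ sets of hard arcs with the following property. For every minimal cut $Z$ of size $k$, some set $A$ in the family is safe for $Z$ and satisfies $\lambda(G+A)=k$.
\end{theorem}

\begin{proof}
Fix $Z$, with source side $X$. Call the vertices of $X$ \emph{alive} and the others \emph{dead}. We may assume $\lambda(G)\ge1$, as otherwise $Z$ is empty.

A \emph{list} is a sequence $\rho=(\rho_0,\dots,\rho_m)$ of vertices with $\rho_0=s$ and $\rho_m=t$. We maintain a set $A$ of safe arcs and a collection of lists. Initially $A$ is empty and the lists are the paths of a maximum flow of $G$. Let $B$ be the union of the maximal dead suffixes of the lists. The algorithm knows the lists but not $B$.

Suppose that $\lambda=\lambda(G+A)<k$. Compute a maximum flow of $G+A$ and its residual graph $R$. We say that $u$ \emph{sees} $v$ if $R$ has a path from $u$ to $v$, possibly of length zero. A \emph{leak} is an arc of $R$ from an alive vertex to a dead one.

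There are at most $d$ leaks. To see this, suppose that the flow uses $z$ arcs of $Z$. Then its paths enter $X$ exactly $z-\lambda$ times. The leaks are the reverses of these entering arcs and the $k-z$ unused arcs of $Z$, so there are $k-\lambda$ of them.

For a list $\rho$ and a vertex $v$ that sees $s$, let $\lev_\rho(v)$ be the largest $y$ such that $v$ sees $\rho_y$. Write $P(x)$ for the vertex at position $x$ of a flow path $P$. Since $P(x+1)$ sees $P(x)$, the function $\lev_\rho$ is defined and nondecreasing along $P$. The algorithm guesses a flow path $P$, a list $\rho$, and one of two operations.
\begin{description}
\item[Join.] For every position $x$ of $P$ except the last, add to $A$ the arc from $\rho_{\lev_\rho(P(x))}$ to $P(x+1)$.
\item[Locate.] Split $P$ into \emph{windows}, the maximal intervals on which $\lev_\rho$ is constant, and number them consecutively. Guess a modulus $p\le(k\log n)^{O(1)}$ and a residue. Create a new list that consists of $s$, the windows whose numbers have this residue (in order), and $t$.
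\end{description}

\begin{claim}\label{cl:join}
If the maximal alive prefix of some flow path contains a vertex that sees a vertex of $B$, then some Join adds only safe arcs and increases $\lambda(G+A)$.
\end{claim}
\begin{proof}
Let $P$ be this path, and let $\rho$ be a list whose dead suffix is seen from the alive prefix of $P$. If $P(x+1)$ is dead, then $P(x)$ sees the whole alive prefix of $P$. So $\rho_{\lev_\rho(P(x))}$ lies in the dead suffix of $\rho$, and the new arc into $P(x+1)$ is safe. After the operation every $P(x)$ sees $P(x+1)$. Hence $s$ sees $t$, and the flow can be increased.
\end{proof}

\begin{claim}\label{cl:locate}
Otherwise, some Locate increases the number of arcs of $Z$ whose head is in $B$.
\end{claim}
\begin{proof}
Let $J$ be the set of vertices that see no vertex of $B$. It contains the alive prefixes of all flow paths, it does not contain $t$, and no arc of $R$ leaves it. Therefore $J$ meets every flow path in a proper prefix, and the set $C$ of arcs of $G+A$ leaving $J$ consists of one soft arc from each flow path.

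If $J$ met every flow path exactly in its alive prefix, then $C$ would be a cut of size $\lambda<k$ contained in $Z$. This contradicts minimality. So $J$ contains the first dead vertex of some flow path. That vertex is the head of an arc of $Z$, so it reaches $t$ in $G$ through dead vertices. This path leaves $J$ by an arc of $C$ with a dead tail.

We thus have a flow path $P$ and a position $a$ such that $P(a)$ is dead and in $J$, while $P(a+1)\notin J$. Choose a list $\rho$ whose dead suffix $\rho_q,\dots,\rho_m$ is seen from $P(a+1)$. Then
\[\lev_\rho(P(a))<q\le\lev_\rho(P(a+1)).\]
In particular a window ends at position $a$.

Call a window after position $a$ \emph{bad} if it contains an alive vertex $v$. Let $y=\lev_\rho(v)$. As $y\ge q$, the vertex $\rho_y$ is dead, so a path in $R$ from $v$ to $\rho_y$ contains a leak. All vertices of this path have $\lev_\rho$ exactly $y$. Different bad windows therefore give different leaks, and there are at most $d$ bad windows.

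Let $c\le a$ be the least position such that $P(c),\dots,P(a)$ are all dead. Then $P(c)$ is the head of an arc of $Z$. It is not in $B$, because it is in $J$. By Observation~\ref{obs:hash}, some modulus and residue select the window of $P(c)$ and no bad window. In the resulting list, $P(c)$ and all later vertices are dead. So $P(c)$ joins $B$.
\end{proof}

A correct Join occurs at most $d$ times. Initially $B$ contains the head of the last arc of $Z$ on each of the $\lambda(G)$ flow paths, and $B$ never shrinks. So a correct Locate also occurs at most $d$ times, and there are never more than $k$ lists. We stop each branch after $2d$ operations, or earlier if $\lambda(G+A)\ge k$, and output $A$. Every operation has $(k\log n)^{O(1)}$ choices.
\end{proof}

A family of size $\binom{k-d}{d}$ can be necessary. Take $k-d$ internal vertices, each with one arc from $s$ and two arcs to $t$. Any $d$ of them, together with $s$, form the source side of a minimal cut of size $k$. The intersection of two such sides is left by fewer than $k$ arcs, so no set $A$ serves both.

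\subsection{Ladders}
\begin{definition}
Let $Z$ be a minimal cut with source side $X$, and let $e\in Z$. A \emph{ladder} for $e$ is a sequence of distinct soft arcs that contains $e$, in which the arcs before $e$ have both ends in $X$ and the arcs after $e$ have both ends outside $X$.
\end{definition}

If $A$ is safe and $\lambda(G+A)=|Z|$, then each path of a maximum flow of $G+A$ contains exactly one arc of $Z$. Its soft arcs form a ladder for that arc. So Theorem~\ref{thm:aug} lets us guess pairwise disjoint ladders for all arcs of $Z$. It remains to choose one position on each ladder.

\begin{lemma}\label{lem:ladder}
Given pairwise disjoint sequences $L_1,\dots,L_h$ of soft arcs with $h\ge1$, one can compute in polynomial time nondecreasing functions $\phi_{ij}$, for $1\le i,j\le h$, with the following properties.
\begin{enumerate}
\item If positions $x_1,\dots,x_h$ satisfy $\phi_{ij}(x_i)\le x_j$ for all $i,j$, then the arcs at these positions form a cut.
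\item If each $L_i$ is a ladder for $e_i$, where $\{e_1,\dots,e_h\}$ is a minimal cut, then the positions of the $e_i$ satisfy all these inequalities.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathrm{Pre}_i(x)$ consist of $s$, the tail of the $x$-th arc of $L_i$, and the ends of all earlier arcs. Let $\mathrm{Suf}_i(x)$ consist of $t$, the head of the $x$-th arc, and the ends of all later arcs. Let $G_0$ be $G$ without the arcs of $L_1,\dots,L_h$. Define $\phi_{ij}(x)$ as the least $y$ such that $G_0$ has no path from $\mathrm{Pre}_i(x)$ to $\mathrm{Suf}_j(y)$, or as $|L_j|+1$ if there is no such $y$. This function is nondecreasing.

For the first property, let $W$ be the set reachable in $G_0$ from $\bigcup_i\mathrm{Pre}_i(x_i)$. It contains $s$ and avoids every $\mathrm{Suf}_j(x_j)$. So an arc of $G$ leaving $W$ lies on some $L_j$, neither before nor after position $x_j$. For the second property, the source side contains all the sets $\mathrm{Pre}$, avoids all the sets $\mathrm{Suf}$, and is left by no arc of $G_0$.
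\end{proof}

\subsection{Optimizing over Ordered Variables}
Consider variables $z_1,\dots,z_p$ with domains $\{1,\dots,N_i\}$. Each value of each variable has an arbitrary cost, possibly infinite. A \emph{comparison} is a constraint $f(z_i)\le g(z_j)$, where each of $f$ and $g$ is nondecreasing or nonincreasing and is given by a table.

\begin{lemma}\label{lem:ordered}
A minimum-cost assignment that satisfies $m$ given comparisons can be found in time $(m+p)^{O(p)}n^{O(1)}$.
\end{lemma}
\begin{proof}
A comparison involving one variable is absorbed into the costs. For the others, fix a direction for each constant function. Call a comparison \emph{even} if $f$ and $g$ have the same direction, and \emph{odd} otherwise. Solving it for either of its variables gives an upper bound $z_i\le U(z_j)$ or a lower bound $z_i\ge L(z_j)$. The integer function $U$ or $L$ is nondecreasing if the comparison is even, and nonincreasing if it is odd.

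\emph{Step 1: reducing to $2p$ comparisons.} For $i=p,p-1,\dots,2$, write all comparisons between $z_i$ and variables of smaller index as bounds on $z_i$. Guess the upper bound $U_0(z_{j_0})$ that is smallest in an optimal assignment. Keep it, and replace every other upper bound $z_i\le U(z_j)$ by the comparison $U_0(z_{j_0})\le U(z_j)$. Treat the lower bounds in the same way.

The new system implies the old one, and the optimal assignment survives the correct guess. The number of comparisons does not grow, and the new ones involve only variables of index less than $i$. After $(m+1)^{2p}$ branches, at most $2p$ comparisons remain.

\emph{Step 2: removing odd cycles.} View the comparisons as edges on the variables. Suppose that there is a cycle with an odd number of odd edges. Rename its variables $z_1,\dots,z_\ell$, put $z_{\ell+1}=z_1$, and write its $r$-th comparison as a bound on $z_{r+1}$ in terms of $z_r$. For $x\in\{1,\dots,N_r\}$ let
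\[h_r(x)=U(x)+\tfrac12+\tfrac{\sigma x}{4N_r}\qquad\text{or}\qquad h_r(x)=L(x)-\tfrac12+\tfrac{\sigma x}{4N_r},\]
according to the kind of bound. Here $\sigma=1$ for an even comparison and $\sigma=-1$ for an odd one. Extend $h_r$ to a piecewise linear bijection of $\mathbb R$, increasing if $\sigma=1$ and decreasing if $\sigma=-1$. On the domains, $z_{r+1}-h_r(z_r)$ is never zero, and its sign determines whether the comparison holds.

The composition $h_\ell\circ\dots\circ h_1$ is decreasing. So it has a fixed point $\theta_1$, which can be computed in polynomial time. Put $\theta_{r+1}=h_r(\theta_r)$. Say that $z_r$ is on the \emph{high} side if $z_r\ge\theta_r$, and on the \emph{low} side otherwise.

In any assignment the side changes an even number of times around the cycle. Hence there is an even edge whose ends are on different sides, or an odd edge whose ends are on the same side. In both cases, the monotonicity of $h_r$ shows that the two sides determine the sign of $z_{r+1}-h_r(z_r)$. Guess this edge and the two sides, and give infinite cost to the values on the other sides. The comparison is now always false, and we discard the branch, or always true, and we delete it. This happens at most $2p$ times, with $O(p)$ choices each time.

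\emph{Step 3: a minimum cut.} Reversing the order of a domain changes the parity of all edges at that variable. As every cycle now has an even number of odd edges, we can make all comparisons even. Each one is then a conjunction of implications between statements of the form $z_i\ge a$. A value $a$ of infinite cost is excluded by the implication from $z_i\ge a$ to $z_i\ge a+1$. The remaining cost is linear in these statements. So we have a minimum-weight closure problem, which is solved by one minimum cut computation~\cite{Picard}.
\end{proof}

\section{Weighted Deletion of Boolean Constraints}
A Boolean relation is \emph{bijunctive} if it is a conjunction of clauses with at most two literals. Its \emph{Gaifman graph} has the positions of the relation as vertices. Two positions are adjacent if the relation implies some clause on these two positions. A graph is \emph{$2K_2$-free} if any two disjoint edges are joined by a third edge. A \emph{language} is a set of relations.

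\defproblem{\WMS}{A set of weighted constraints, each applying a relation of $\Gamma$ to a tuple of variables, and an integer $k$.}{Among the sets of at most $k$ constraints whose deletion leaves a satisfiable formula, find one of minimum weight, if there is any.}

A constraint can be made undeletable by including $k+1$ copies of it.

\subsection{Proof of Theorem~\ref{thm:sat}}
Pad each unary relation with an unconstrained second position. Then every relation is the conjunction of the clauses on two distinct positions that it implies. We associate all these clauses with each constraint. Their number is bounded by a constant $b$ depending on $\Gamma$.

\medskip\noindent\textbf{The Reduction.}
We start with the usual compression step. The $O^*(15^k)$ algorithm for {\sc Almost-2-SAT}~\cite{RS09}, run with budget $bk$, either shows that there is no solution or gives an assignment $\alpha$ that violates at most $bk$ constraints. Guess the values that an optimal assignment gives to the variables of these constraints. This decides which of them are deleted, so we remove them and adjust $k$. What remains is a formula satisfied by $\alpha$ and a consistent set $S$ of literals that must be true.

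The \emph{implication graph} $D$ has the literals and two further vertices $s$ and $t$. For each $\ell\in S$ it has hard arcs $s\to\ell$ and $\bar\ell\to t$. For each clause $(\ell\vee\ell')$ of each constraint it has two soft arcs $\bar\ell\to\ell'$ and $\bar\ell'\to\ell$, which we call \emph{twins}. Write $\bar e$ for the twin of $e$. For a set $C$ of clauses, $D-C$ is obtained by deleting their arcs. In $D-C$, a literal $\ell$ is reachable from $s$ if and only if $\bar\ell$ reaches $t$.

The clauses outside $C$ can be satisfied with $S$ true if and only if $D-C$ has no $s$--$t$ path. Necessity is clear. Conversely, if there is no such path, the literals reachable from $s$ are consistent. Make them true and use $\alpha$ on the other variables.

Let $Q$ be an optimal set of constraints. We may assume that it is nonempty. Among the clauses of $Q$, choose an inclusion-minimal set $C$ such that $D-C$ has no $s$--$t$ path. Since weights are positive, every constraint of $Q$ has a clause in $C$. Let $X$ be the set reachable from $s$ in $D-C$, and let $Z$ be the set of arcs leaving $X$. Note that $|Z|\le2bk$.

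\begin{claim}\label{cl:min}
The set $Z$ is a minimal cut with source side $X$, and it contains an arc of every clause in $C$. If $e\in Z$ and $\bar e\notin Z$, then both ends of $e$ are false under $\alpha$.
\end{claim}
\begin{proof}
Restoring a clause of $C$ creates an $s$--$t$ path, which must leave $X$ by an arc $e=(u\to v)$ of this clause. So $e\in Z$. It remains to show that the head of each arc of $Z$ reaches $t$ in $D-Z$, and to prove the last statement.

If $\bar e=(\bar v\to\bar u)$ is also in $Z$, then $u,\bar v\in X$. So the heads $\bar u$ and $v$ both reach $t$ in $D-C$.

Suppose that $\bar e\notin Z$. As $\bar u\notin X$, we have $\bar v\notin X$, so $v$ does not reach $t$ in $D-C$. The new path therefore uses $\bar e$ after $e$. Its part after $e$ leads from $v$ to $t$ and avoids $Z$. It also contains a path of soft arcs from $v$ to $\bar v$. Soft arcs preserve truth under $\alpha$, so $v$ is false under $\alpha$, and hence so is $u$.
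\end{proof}

Guess $|Z|$ and apply Theorem~\ref{thm:aug}. We obtain pairwise disjoint ladders $L_e$, one for each $e\in Z$. Guess their partition into groups according to the constraint $c\in Q$ that owns $e$. For each group, guess the relation of $c$, and for each $e$ in the group guess which arc of that relation it is. Finally, number all constraints. By Observation~\ref{obs:hash} we can guess a modulus under which the members of $Q$ have distinct residues, and also these residues. All this takes $(k\log n)^{O(k)}$ branches.

A \emph{candidate} for $c\in Q$ is a constraint $c'$ with the relation and the residue of $c$, such that for every $e$ in the group of $c$, the corresponding arc $e(c')$ of $c'$ lies on $L_e$. The constraint $c$ is a candidate. Any other candidate $c'$ is outside $Q$, so no arc of $c'$ leaves $X$, and $e(c')$ is strictly before or strictly after $e$ on $L_e$.

Two distinct arcs $e,f$ in the group of $c$ give every candidate $c'\ne c$ a \emph{pattern} in $\{\text{before},\text{after}\}^2$. Call $e$ and $f$ \emph{linked} if at least one of the four patterns does not occur.

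\begin{claim}\label{cl:link}
The links connect all arcs in the group of $c$.
\end{claim}
\begin{proof}
Here we view literals as signed positions of the relation, so they make sense in every candidate. Let $\ell$ be an end of $e$ and $\ell'$ an end of $f$. For a candidate $c'\neq c$, the literal $\ell$ is in $X$ exactly when $e(c')$ is before $e$, and likewise for $\ell'$ and $f$. Recall that $X$ is consistent and closed under the arcs of $c'$. This gives two rules.
\begin{itemize}
\item If $\ell=\ell'$, or the relation has the clause $(\bar\ell\vee\ell')$, then (before, after) does not occur. The same holds with $e$ and $f$ exchanged.
\item If $\ell'=\bar\ell$, or the relation has the clause $(\bar\ell\vee\bar\ell')$, then (before, before) does not occur.
\end{itemize}
So arcs that share a position are linked. In particular, twins are linked.

Suppose that $e$ and $f$ share no position. They give two disjoint edges of the Gaifman graph. Hence the relation has a clause on the positions of some end $\ell$ of $e$ and some end $\ell'$ of $f$. The two rules apply unless this clause is $(\ell\vee\ell')$. In that case $\alpha$ makes one of its literals true in $c$, say $\ell$. By Claim~\ref{cl:min}, the twin $\bar e$ is in $Z$, and hence in the group. It is linked to $e$. It has the end $\bar\ell$, so the first rule links it to $f$.
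\end{proof}

Guess the links and a missing pattern for each. There are constantly many choices per group. We now filter the candidates, in a way similar to the treatment of bundles in~\cite{FA1}. Discard a candidate $c_1$ if, for some link, some other candidate has the missing pattern relative to $c_1$. The constraint $c$ is not discarded.

For each link, the two ladders order the remaining candidates either in the same way or in opposite ways. By Claim~\ref{cl:link}, we can number the remaining candidates so that the position of $e(c')$ on $L_e$ is a monotone function of the number of $c'$, for every $e$ in the group.

Introduce one variable per group. Its values are the remaining candidates, and their costs are their weights. The inequalities of Lemma~\ref{lem:ladder} become $O(k^2)$ comparisons between these variables. Every solution selects at most $k$ constraints whose arcs contain a cut of $D$, and $Q$ is one of the solutions. So Lemma~\ref{lem:ordered} finds an optimal set in time $2^{O(k\log k)}n^{O(1)}$. This completes the proof of Theorem~\ref{thm:sat}. \qed

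\subsection{Edge Deletion disjoint from Matching}
As noted in~\cite{FA3}, the languages of Theorem~\ref{thm:sat} include those of {\sc Almost-2-SAT}, {\sc Coupled Min-Cut}, and $\ell$-{\sc Chain SAT} for fixed $\ell$. We add the following two problems.

\begin{corollary}
Given an edge-weighted graph $G$, a maximum matching $M$ and an integer $k$, one can find in time $2^{O(k\log k)}n^{O(1)}$ a minimum-weight set $F$ of at most $k$ edges outside $M$ such that $G-F$ is \Konig, if there is one. The same holds with ``stable'' in place of ``\Konig''.
\end{corollary}
\begin{proof}
By Observation~\ref{obs:tight} we need a cover of $G-F$ that is tight for $M$. For \Konig{} graphs this is the {\sc Almost-2-SAT} formulation of~\cite{MNRV}, with weights on the clauses of the edges outside $M$.

For stable graphs, use variables $z_v$ and $o_v$ for the statements $y_v=0$ and $y_v=1$. The undeletable constraints are $(\bar z_v\vee\bar o_v)$ for every vertex, $(z_v)$ for every missed vertex, and $z_u\leftrightarrow o_v$ and $z_v\leftrightarrow o_u$ for every $uv\in M$. Every other edge $uv$ gives the weighted constraint
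\[(\bar z_u\vee o_v)\wedge(\bar z_v\vee o_u)\wedge(\bar z_u\vee\bar o_u)\wedge(\bar z_v\vee\bar o_v),\]
which expresses $y_u+y_v\ge1$. Its Gaifman graph has four vertices and contains a four-cycle, so it is $2K_2$-free.
\end{proof}

\section{Weighted Directed Feedback Vertex Set}\label{sec:dfvs}
In this section we prove Theorem~\ref{thm:dfvs}.

\defproblem{\WDFVS}{A vertex-weighted digraph and an integer $k$.}{Among the sets of at most $k$ vertices that meet every directed cycle, find one of minimum weight, if there is any.}

\noindent\textbf{The Reduction.}
We follow Chen et al.~\cite{CLLOR}. Their $4^kk!\,n^{O(1)}$ time algorithm either shows that there is no solution or finds an unweighted solution of size $r\le k$. We may assume $r\geq 1$. Replace every vertex by a soft arc of the same weight, and make the original arcs hard. We now look for a set of soft arcs that meets every cycle, and we know $r$ vertices that meet every cycle.

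Guess the order $w_1,\dots,w_r$ of these vertices in a topological order of the graph that remains after deleting an optimal solution $Z$. Split each $w_i$ into a vertex $s_i$ with its outgoing arcs and a vertex $t_i$ with its incoming arcs. Call the resulting graph $G$. For $1\le m\le r$, let $G_m$ be $G$ together with hard arcs from a new vertex $s$ to $s_m,\dots,s_r$ and from $t_1,\dots,t_m$ to a new vertex $t$. We call $m$ a \emph{level}.

The set $Z$ is a cut of every $G_m$. Conversely, a set that is a cut of every $G_m$ meets all cycles. Indeed, if $w_m$ is the vertex of largest index on a cycle, then the cycle contains a path from $s_m$ to some $t_i$ with $i\le m$.

\begin{claim}\label{cl:nested}
There are minimal cuts $Z_m$ of $G_m$, with source sides $X_m$, such that $X_1\supseteq\dots\supseteq X_r$ and $Z=Z_1\cup\dots\cup Z_r$.
\end{claim}
\begin{proof}
Let $R_m$ be the set reachable from $s$ in $G_m-Z$. Let $Y_m$ be the set of vertices that reach $t$ in $G_m-R_m$. Let $Z_m$ be the set of arcs entering $Y_m$. Their tails lie in $R_m$. So $Z_m\subseteq Z$, and $Z_m$ is a minimal cut.

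We have $R_{m+1}\subseteq R_m$, and hence $Y_m\subseteq Y_{m+1}$. A path from $s$ in $G_{m+1}-Z_{m+1}$ never enters $Y_{m+1}$, so it avoids $Z_m$. Thus $X_{m+1}\subseteq X_m$. Finally, $\bigcup_mZ_m$ is a solution contained in $Z$, and so it equals $Z$.
\end{proof}

Since the source sides are nested, the set $I_e=\{m:e\in Z_m\}$ is an interval for every $e\in Z$. Guess $|Z|$ and these intervals. Number the soft arcs, and guess a modulus under which the arcs of $Z$ have distinct residues, as well as these residues. Let $E_e$ be the residue class of $e$. These guesses take $(k\log n)^{O(k)}$ branches.

A sequence is \emph{valid for $e$ at level $m$} if it consists of arcs of $E_e$ and is a ladder for $e$ with respect to $Z_m$. We want, for each $e$, a single sequence that is valid at all levels of $I_e$. Treating the levels separately would give an exponent of order $k^2\log k$. The next two claims allow us to share the work.

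\begin{claim}\label{cl:merge}
Given $L$ valid for $e$ at level $a$, and $L'$ valid for $e$ at level $b>a$, one can compute a sequence that is valid for $e$ at all levels from $a$ to $b$.
\end{claim}
\begin{proof}
Consider the arcs common to $L$ and $L'$. Keep such an arc $f$ if no common arc is before $f$ in $L'$ and after $f$ in $L$. The two sequences order the kept arcs in the same way, and we output them in this order.

An arc before $e$ in $L'$ has its ends in $X_b\subseteq X_a$, so it is not after $e$ in $L$. Hence $e$ is kept. Kept arcs before $e$ have their ends in $X_b$, and kept arcs after $e$ have their ends outside $X_a$. The claim follows as the source sides are nested.
\end{proof}

\begin{claim}\label{cl:level}
Given sequences valid at level $m$ for all but $d$ arcs of $Z_m$, one can guess valid sequences for the remaining $d$ arcs with $(k\log n)^{O(d)}$ branches.
\end{claim}
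\begin{proof}
For each given sequence $f_1,\dots,f_N$, add hard arcs to $G_m$ from $s$ to the tail of $f_1$, from the head of each $f_i$ to the tail of $f_{i+1}$, and from the head of $f_N$ to $t$. These arcs are safe for $Z_m$. The classes $E_e$ are disjoint, so the maximum flow is now at least $|Z_m|-d$.

Apply Theorem~\ref{thm:aug}, whose excess is at most $d$. For each remaining arc $e$, guess the flow path that contains it, and take the arcs of $E_e$ on that path in their order.
\end{proof}

\noindent\textbf{The Algorithm.}
We process the levels by repeated halving. Start with the open interval $(0,r+1)$. Given an open interval that contains a level, process its middle level $m$ and recurse on the two parts.

For each $e\in Z$ we maintain a sequence that is valid at all levels from the smallest to the largest processed level of $I_e$. When level $m$ is processed, say that $e\in Z_m$ \emph{pays} if $m$ does not lie between two processed levels of $I_e$. The arcs that do not pay already have valid sequences at level $m$. We obtain sequences for the paying arcs by Claim~\ref{cl:level}. If such an arc has an earlier sequence, we combine the two by Claim~\ref{cl:merge}.

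\begin{claim}\label{cl:pay}
Every arc pays $O(\log k)$ times.
\end{claim}
\begin{proof}
Suppose that $e$ pays at the middle level $m$ of the interval $(a,b)$. Each of $a$ and $b$ is either an already processed level or not a level at all. So $I_e$ contains $m$ but does not contain both $a$ and $b$. Hence an endpoint of $I_e$ lies in $(a,b)$. The intervals at one depth of the recursion are disjoint, so $e$ pays at most twice per depth.
\end{proof}

The total number of branches is therefore $(k\log n)^{O(k\log k)}$, which is at most $2^{O(k\log^2k)}n^{O(1)}$. In the correct branch, every $e\in Z$ has a sequence $L_e$ that is valid throughout $I_e$.

Introduce one variable for each $e$. Its values are the positions on $L_e$, and their costs are the weights of the arcs. For every level $m$ with $Z_m\ne\emptyset$, impose the inequalities of Lemma~\ref{lem:ladder} for the graph $G_m$ and the sequences $L_e$ with $m\in I_e$. If $Z_m$ is empty, then $G_m$ has no $s$--$t$ path and nothing is needed.

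This gives at most $k^3$ comparisons on at most $k$ variables. Every solution selects at most $k$ arcs that form a cut of every $G_m$, and $Z$ is one of the solutions. Lemma~\ref{lem:ordered} finds one of minimum weight. This completes the proof of Theorem~\ref{thm:dfvs}. \qed

\section{Conclusion}
Edge deletion to a stable graph behaves like edge deletion to a \Konig{} graph. It is W[1]-hard in general, and it is FPT, even with weights, once a maximum matching is prescribed. More generally, the weighted problems studied here can be solved with exponents that are within a factor $\log^2k$ of linear.

We have not obtained single-exponential algorithms. The example after Theorem~\ref{thm:aug} shows that the exponent $d\log k$ cannot be improved when $d\le k^{1-\varepsilon}$, but it leaves room for a family of size $2^{O(k)}n^{O(1)}$ in general.

We end with two open problems. Can the weighted version of {\sc Almost-2-SAT} be solved in time $2^{O(k)}n^{O(1)}$? Can the extra logarithm in Theorem~\ref{thm:dfvs}, which arises only in Claim~\ref{cl:pay}, be removed?

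\begin{thebibliography}{99}
\bibitem{BCKPS} A.~Bock, K.~Chandrasekaran, J.~K\"onemann, B.~Peis and L.~Sanit\`a. Finding small stabilizers for unstable graphs. \emph{Mathematical Programming} 154, 2015.
\bibitem{CGKPSW} K.~Chandrasekaran, C.~Gottschalk, J.~K\"onemann, B.~Peis, D.~Schmand and A.~Wierz. Additive stabilizers for unstable graphs. arXiv:1608.06797.
\bibitem{CLLOR} J.~Chen, Y.~Liu, S.~Lu, B.~O'Sullivan and I.~Razgon. A fixed-parameter algorithm for the directed feedback vertex set problem. \emph{Journal of the ACM} 55(5), 2008.
\bibitem{book} M.~Cygan, F.~V.~Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk and S.~Saurabh. \emph{Parameterized Algorithms}. Springer, 2015.
\bibitem{DDFGM} K.~Dehaleesan, P.~G.~Drange, F.~V.~Fomin, P.~A.~Golovach and L.~Morelle. An FPT algorithm for diverse minimum $s$-$t$ cuts. arXiv:2607.03266.
\bibitem{FA1} E.~J.~Kim, S.~Kratsch, M.~Pilipczuk and M.~Wahlstr\"om. Flow-augmentation I: Directed graphs. arXiv:2111.03450. Preliminary version in STOC 2022.
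\bibitem{FA2} E.~J.~Kim, S.~Kratsch, M.~Pilipczuk and M.~Wahlstr\"om. Flow-augmentation II: Undirected graphs. arXiv:2007.09018. Preliminary version in SODA 2021.
\bibitem{FA3} E.~J.~Kim, S.~Kratsch, M.~Pilipczuk and M.~Wahlstr\"om. Flow-augmentation III: Complexity dichotomy for Boolean CSPs parameterized by the number of unsatisfied constraints. arXiv:2207.07422. Preliminary version in SODA 2023.
\bibitem{LSX} D.~Lokshtanov, S.~Saurabh and J.~Xue. Single-exponential algorithms for directed feedback vertex set on planar digraphs. arXiv:2609.32728.
\bibitem{MNRV} D.~Majumdar, R.~Neogi, V.~Raman and S.~Vaishali. Tractability of K\"onig edge deletion problems. arXiv:1811.04560.
\bibitem{Picard} J.-C.~Picard. Maximal closure of a graph and applications to combinatorial problems. \emph{Management Science} 22(11), 1976.
\bibitem{RS09} I.~Razgon and B.~O'Sullivan. Almost 2-SAT is fixed-parameter tractable. \emph{Journal of Computer and System Sciences} 75(8), 2009.
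\end{thebibliography}

\end{document}
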